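\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\X}{{\mathbb X}}
\newcommand{\bx}{{\mathbf x}}
\newcommand{\sgn}{\operatorname{sgn}}

\title[Nodal domains of electronic ground states]{Two nodal domains for ground states of interacting electrons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the conjecture, going back to Ceperley, that a fermionic ground state has exactly two nodal domains. For any number of electrons in three dimensions with Coulomb repulsion, we prove it for an open and dense set of external one-electron potentials. We also prove it, with no genericity assumption, for all atomic ions of sufficiently large nuclear charge and for the closed-shell electron gas at high density.
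\end{abstract}

\maketitle

\section{Introduction and results}

Let $\X$ be either $\R^3$ or the torus $\R^3/2\pi\Z^3$, and let $w$ be the Coulomb potential on $\X$. Thus $w(x)=1/|x|$ on $\R^3$, while on the torus $w$ is the solution of $-\Delta w=4\pi(\delta-(2\pi)^{-3})$ with mean zero. We consider $N$ electrons in $\X$, described by
\begin{equation}\label{H}
  H=\sum_{j=1}^N\big(-\Delta_j+V(x_j)+u(x_j)\big)
    +\lambda\sum_{1\le i<j\le N}w(x_i-x_j).
\end{equation}
Here $V(x)=-\sum_lZ_l\,w(x-R_l)$ is the potential of finitely many nuclei (possibly none), and $\lambda\ge0$. The additional potential $u$ belongs to the space $\mathcal U$ of real, bounded, uniformly continuous functions on $\X$, with the supremum norm. We write $n=3N$, $\bx=(x_1,\dots,x_N)$ and $\nabla=(\nabla_1,\dots,\nabla_N)$.

Suppose that $N_1$ electrons have spin up and $N_2=N-N_1$ have spin down, where $\max(N_1,N_2)\ge2$. The group $\Gamma=\mathfrak S_{N_1}\times\mathfrak S_{N_2}$ permutes electrons of equal spin, and $H$ is always restricted to the functions with
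\begin{equation}\label{anti}
  \psi(\gamma\bx)=\sgn(\gamma)\psi(\bx)\quad\text{for all }\gamma\in\Gamma .
\end{equation}
The even elements of $\Gamma$ form a subgroup $\Gamma^+$ of index two. By a \emph{ground state} we mean a real eigenfunction whose eigenvalue $E$ is the bottom of the spectrum. Its \emph{nodal domains} are the connected components of $\{\psi\ne0\}$. By \eqref{anti} there are at least two of them.

Courant's theorem is of little use here, because $E$ need not be a low eigenvalue of the unrestricted operator. Ceperley \cite{Cep} showed that all nodal domains of a ground state are related by permutations, which bounds their number by $N_1!\,N_2!$. For free fermions he found numerically that there are only two. The statement that two is the correct number for fermionic ground states is known as the \emph{two nodal domains conjecture}; see \cite{Bre}. It concerns the region in which the random walk of fixed-node quantum Monte Carlo takes place.

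Mitas \cite{Mit1,Mit2} proved the conjecture for several closed-shell models of non-interacting fermions of equal spin. When both spins are present such models have four nodal domains, and he showed that suitable correlated trial functions have two. For beryllium see \cite{BCR}. We know of no earlier proof for exact ground states of an arbitrary number of electrons with Coulomb interaction.

Let $\mathcal B\subset\mathcal U$ be the open set of those $u$ for which the bottom of the spectrum of $H$ is an isolated eigenvalue of finite multiplicity. On the torus $\mathcal B=\mathcal U$. On $\R^3$, with $\lambda=1$, we have $0\in\mathcal B$ for all neutral or positively charged atoms and molecules \cite{ZS}. Our main result is that the conjecture holds generically.

\begin{thm}\label{thm:generic}
Fix $\X$, the nuclei, the numbers $N_1,N_2$, and $\lambda>0$.

Then the set of $u\in\mathcal B$ for which every ground state of $H$ has exactly two nodal domains is open and dense in $\mathcal B$.
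\end{thm}

\begin{remark}
\(\,\)
\begin{enumerate}
\item[(i)] The interaction need not be weak, and $E$ may be degenerate.
\item[(ii)] If one starts from $u=0$, the proof gives a perturbation that is periodic, real analytic, and arbitrarily small in any $C^k$ norm.
\item[(iii)] Uhlenbeck's results on generic eigenfunctions \cite{Uhl} use perturbations that are arbitrary functions of all $3N$ variables. We only vary a function of three variables. This restriction matters, since the theorem is false for $\lambda=0$ (Example~\ref{ex:four}).
\end{enumerate}
\end{remark}

For weakly coupled atoms and for the dense electron gas no perturbation is needed. We call $M$ a \emph{closed-shell number} if $M=\#\{k\in\Z^3:|k|<K\}$ for some $K\ge0$.

\begin{thm}\label{thm:weak}
Let $u=0$ and fix $N_1,N_2$. There are $Z_0,\lambda_0>0$ such that every ground state of $H$ has exactly two nodal domains in each of the following cases.
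\begin{enumerate}
\item[\rm(a)] $\X=\R^3$, $\lambda=1$, and there is one nucleus, of charge $Z>Z_0$.
\item[\rm(b)] $\X$ is the torus, there are no nuclei, $N_1$ and $N_2$ are closed-shell numbers, and $0<\lambda<\lambda_0$.
\end{enumerate}
\end{thm}

\begin{remark}
\(\,\)
\begin{enumerate}
\item[(i)] Part (a) covers all $N_1,N_2$, including open shells.
\item[(ii)] We have no estimate of $Z_0$ or $\lambda_0$, and we do not know whether the exceptional set in Theorem~\ref{thm:generic} is empty. In particular, we do not decide the conjecture for a prescribed neutral atom at exactly $u=0$.
\end{enumerate}
\end{remark}

Our starting point is the argument by which Fournais, M.~and T.~Hoffmann-Ostenhof and \O stergaard S\o rensen \cite{FHHS} prove that the spherically averaged density of an atomic ground state is positive. If a ground state vanishes on the boundary of a permutation invariant open set, then its restriction to that set is again a minimizer, and unique continuation applies. They use this for the set $\{\max_j|x_j|<r\}$. Applied to the orbit of a nodal domain, it gives Ceperley's result quoted above.

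In Section~\ref{sec:crit} we combine this with a topological argument. We find that a third nodal domain forces the nodal set to be singular along a manifold of codimension two. In Section~\ref{sec:gen} we show that rapidly oscillating one-electron potentials, acting through the repulsion, destroy such singularities. In Section~\ref{sec:weak} the same role is played by the cusp at a collision of two electrons.

\section{Proof of a criterion for two nodal domains}\label{sec:crit}

Let $\Sigma\subset\X^N$ be the set where two electrons, or an electron and a nucleus, coincide. It is a finite union of submanifolds of codimension three, so it disconnects no connected open set. Eigenfunctions of $H$ are locally Lipschitz \cite{Kato} and cannot vanish on an open set \cite[Theorem XIII.57]{RS4}. If $u$ is real analytic, they are real analytic off $\Sigma$. In this section $\lambda=0$ is allowed.

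The first lemma is the tiling property of \cite{Cep}, proved by the restriction argument of \cite{FHHS}.

\begin{lemma}\label{lem:tiling}
The group $\Gamma$ acts transitively on the nodal domains of a ground state $\psi$. In particular, $\psi$ has exactly two nodal domains if and only if one of them is invariant under $\Gamma^+$.
\end{lemma}

\begin{proof}
Let $\Omega$ be a nodal domain and $U=\bigcup_{\gamma\in\Gamma}\gamma\Omega$. Since $\psi=0$ on $\partial U$, the function $\psi_U=1_U\psi$ is locally Lipschitz, with gradient $1_U\nabla\psi$ almost everywhere. It satisfies \eqref{anti} and lies in $W^{1,2}$. Testing $H\psi=E\psi$ with $\psi_U$ shows that the quadratic form of $H$ equals $E\|\psi_U\|^2$ at $\psi_U$. Hence $\psi_U$ is a ground state. It cannot vanish on an open set, so $U$ contains every nodal domain.

The number of nodal domains is therefore the index of the stabilizer of $\Omega$. By \eqref{anti} this stabilizer is contained in $\Gamma^+$.
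\end{proof}

\begin{lemma}\label{lem:stable}
Let $\psi_\nu$ and $\psi$ be ground states of operators of the form \eqref{H}, and suppose that $\psi_\nu\to\psi$ locally uniformly off $\Sigma$.

Then two points off $\Sigma$ in the same nodal domain of $\psi$ lie in the same nodal domain of $\psi_\nu$ for large $\nu$. If $\psi$ has exactly two nodal domains, so has $\psi_\nu$ for large $\nu$.
\end{lemma}

\begin{proof}
Join the two points by a path that avoids $\Sigma$ and on which $\psi\ne0$. Then $\psi_\nu\ne0$ on this path for large $\nu$. For the second statement, apply the first to the pairs $\bx,\gamma\bx$ with $\gamma\in\Gamma^+$, and use Lemma~\ref{lem:tiling}.
\end{proof}

A \emph{crossing} of $\psi$ is a non-empty connected real analytic submanifold of $\X^N\setminus\Sigma$ of dimension $n-2$, not necessarily closed, on which $\psi$ and $\nabla\psi$ vanish.

\begin{prop}\label{prop:tree}
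Let $u$ be real analytic. A ground state without crossings has exactly two nodal domains.
\end{prop}

\begin{proof}
The analytic set $C=\{\bx\notin\Sigma:\psi(\bx)=0,\ \nabla\psi(\bx)=0\}$ is a countable union of analytic submanifolds \cite{BM}. By assumption they all have codimension at least three. Let $B\subset\X$ be a small open ball. The set
\[
  \mathcal M=B^N\setminus(\Sigma\cup C)
\]
is open and $\Gamma$-invariant. By transversality, paths and discs in $B^N$ can be moved off $\Sigma\cup C$. So $\mathcal M$ is connected and simply connected. In $\mathcal M$, the zero set of $\psi$ is a closed smooth hypersurface across which $\psi$ changes sign.

Form the graph whose vertices are the components of $\mathcal M\cap\{\psi\ne0\}$ and whose edges are the components of $\mathcal M\cap\{\psi=0\}$. Each edge joins the positive and the negative component on its two sides. The graph is connected because $\mathcal M$ is. A cycle in the graph would give a loop in $\mathcal M$ that meets one component of the hypersurface exactly once, transversally. This is impossible, since a contractible loop has even intersection number with a closed hypersurface. Thus the graph is a tree.

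The finite group $\Gamma$ acts on this tree. It preserves the finite subtree spanned by an orbit, and hence the centre of that subtree, which is a vertex or an edge. No vertex is invariant, because odd permutations change the sign of $\psi$. So an edge is invariant, and its positive end is invariant under $\Gamma^+$. The nodal domain containing that end is then $\Gamma^+$-invariant, and Lemma~\ref{lem:tiling} applies.
\end{proof}

\section{Proof of genericity}\label{sec:gen}

Let $\lambda>0$, let $u\in\mathcal B$ be real analytic, and let $\psi$ be a ground state. Write $H=-\Delta+W$ and $L=H-E$. Let $\Pi$ be the orthogonal projection onto $\ker L$, and let $G=L^{-1}(1-\Pi)$ be the reduced resolvent. For a function $v$ on $\X$ put $U_v(\bx)=\sum_jv(x_j)$.

We say that a crossing $Y$ has \emph{order} $m$ if $\psi$ vanishes to order exactly $m$ at each of its points. The order of vanishing is finite and upper semicontinuous, so every crossing contains one of some order $m\ge2$. At a point of such a $Y$, the leading Taylor polynomial of $\psi$ is harmonic, because $\Delta\psi=(W-E)\psi$. It depends only on the two normal coordinates. Hence it equals
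\begin{equation}\label{lead}
  \operatorname{Im}\zeta^m
\end{equation}
for a linear complex coordinate $\zeta$ on the normal plane.

Adding $v$ to $u$ changes $\psi$ to first order by $-GU_v\psi$. The next lemma says that keeping a crossing imposes infinitely many conditions on $v$.

\begin{lemma}\label{lem:key}
Let $Y$ be a crossing of $\psi$ of order $m$. Then the linear map
\begin{equation}\label{map}
  v\longmapsto\big(\partial^\alpha GU_v\psi\big|_Y\big)_{|\alpha|\le m-2}
\end{equation}
has infinite rank on the real trigonometric polynomials with frequencies in $\Z^3$.
\end{lemma}

\begin{proof}
Suppose that the rank is finite. Then it is also finite on complex trigonometric polynomials.

\smallskip
\emph{Step 1: High frequencies.} For $1\le j\le N$ and $k\in\C^3$, let $D=k\cdot\nabla_j$. Define functions $a_l=a_l^{j,k}$ off $\Sigma$ by
\begin{equation}\label{rec}
  a_{-1}=0,\qquad a_0=\psi,\qquad a_l=2Da_{l-1}+(k\cdot k)\,La_{l-2}.
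\end{equation}
They are polynomials in $k$. We claim that for all $j,k,l$,
\begin{equation}\label{vanish}
  \partial^\alpha a_l=0\ \text{ on }Y\quad\text{whenever }|\alpha|\le m-2 .
\end{equation}

Fix $z\in Y$. The normal space of $Y$ at $z$ has dimension two. So, for $k\in\Z^3$ outside finitely many planes, all the functions $k\cdot x_j$ and $k\cdot(x_i-x_j)$, $i\ne j$, have non-zero differential along $Y$ at $z$. A polynomial vanishing at all such $k$ is zero. It therefore suffices to prove \eqref{vanish} near $z$ for such a $k$.

Let $v=e^{itk\cdot x}$ with $t\in\mathbb N$, $t\to\infty$. Fix a large integer $K$ and put
\[
  b_{j,t}=\sum_{l=0}^K i^l\,t^{-2-l}|k|^{-2-2l}a_l^{j,k},\qquad
  r_t=GU_v\psi-\sum_{j=1}^N e^{itk\cdot x_j}b_{j,t}.
\]
We have $e^{-itk\cdot x_j}Le^{itk\cdot x_j}=t^2|k|^2-2itD+L$. By \eqref{rec}, this operator maps $b_{j,t}$ to $\psi+O(t^{-K-1})$, in every $C^s$ norm near $z$. Moreover $LGU_v\psi=U_v\psi-\Pi U_v\psi$, and $\Pi U_v\psi$ stays bounded in the finite-dimensional space $\ker L$. Thus, near $z$, $Lr_t$ is bounded in $C^{K+1}$ and $r_t$ is bounded in $L^2$. By interior elliptic estimates, $r_t$ is bounded in $C^K$ near $z$.

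Let $\chi$ be a smooth function on $Y$ supported close to $z$, and let $|\alpha|\le m-2$. Apply $\partial^\alpha$ to the definition of $r_t$, multiply by $\chi e^{-itk\cdot x_j}$, and integrate over $Y$. By the choice of $k$ we may integrate by parts in the following terms.
\begin{itemize}
\item The term $\partial^\alpha r_t$ contributes $O(t^{m-K})$.
\item Each term of the sum with index different from $j$ contributes $O(t^{-\infty})$.
\item The functions $\partial^\alpha GU_v\psi|_Y$ are $O(t^m)$ near $z$ and lie in a fixed finite-dimensional space of smooth functions. So they are $O(t^m)$ in every $C^s$ norm there, and contribute $O(t^{-\infty})$.
\end{itemize}
What remains is
\[
  \int_Y\chi\,e^{-itk\cdot x_j}\,\partial^\alpha\big(e^{itk\cdot x_j}b_{j,t}\big)=O(t^{m-K}).
\]
We now use induction on $|\alpha|$. If \eqref{vanish} is known for derivatives of lower order, the integrand is $\chi\,\partial^\alpha b_{j,t}$. Since $K$ and $\chi$ are arbitrary, comparing powers of $t$ gives \eqref{vanish}.

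\smallskip
\emph{Step 2: The case $m\ge3$.} We have $a_2=4D^2\psi$. For real $k$, by \eqref{lead}, its Taylor term of degree $m-2$ at a point of $Y$ is
\[
  4m(m-1)\operatorname{Im}\big((D\zeta)^2\zeta^{m-2}\big).
\]
This vanishes by \eqref{vanish}. If $m\ge3$, it follows that $D\zeta=0$ for all $j$ and $k$, which is absurd.

\smallskip
\emph{Step 3: The shape of a crossing of order two.} Now let $m=2$. Locally $\psi$ is an indefinite quadratic form, with analytic coefficients, in two defining functions of $Y$. So $\psi=fg$ and $Y=\{f=g=0\}$, where $f,g$ are real analytic with independent gradients.

On $Y$ we have $0=a_2=8(Df)(Dg)$ for all $k$. Hence, at each point of $Y$, the non-empty sets
\[
  J_f=\{j:\nabla_jf\ne0\},\qquad J_g=\{j:\nabla_jg\ne0\}
\]
are disjoint. After shrinking $Y$ they do not depend on the point. Fix $j\in J_f$ and $z\in Y$. We show that
\begin{equation}\label{cyl}
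  \nabla_jg=0\quad\text{on }\{g=0\}\text{ near }z .
\end{equation}

Extend $f$ and $g$ holomorphically near $z$. Take $k\in\C^3$ with $k\cdot k=0$ and $k\cdot\nabla_jf(z)\ne0$. Then $a_l=(2D)^l\psi$. By \eqref{vanish}, $\psi$ vanishes on the complex lines obtained from points of the complexification of $Y$ by moving $x_j$ in the direction $k$. On each such line $f$ has a simple zero, so $g$ vanishes identically on it. These lines are transversal to $\{f=0\}$, and therefore fill a neighbourhood of $z$ in the complex hypersurface $\{g=0\}$. Thus $k\cdot\nabla_jg=0$ there. The admissible $k$ span $\C^3$, which proves \eqref{cyl}. In other words, the hypersurface $\{g=0\}$ is locally invariant under translations of $x_j$.

\smallskip
\emph{Step 4: The effect of the repulsion.} Keep this $j$ and let $k$ be a real unit vector. Write $W'=DW$ and $W''=D^2W$. Differentiating $L\psi=0$ gives
\begin{equation}\label{comm}
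  LD^p\psi=-\sum_{q=1}^p\binom pq(D^qW)\,D^{p-q}\psi .
\end{equation}
From \eqref{rec} and \eqref{comm},
\[
  a_3=8D^3\psi-2W'\psi,\qquad a_4=16D^4\psi-12W'D\psi-8W''\psi .
\]
Let $\equiv$ denote equality on $\{g=0\}$. By \eqref{cyl}, $D$ preserves this relation, and so $D^p\psi\equiv0$ for all $p\ge0$. With \eqref{comm} this gives $L(\varphi D^p\psi)\equiv-2\nabla\varphi\cdot\nabla D^p\psi$ for every smooth $\varphi$. Therefore
\begin{align*}
  a_5&=2Da_4+La_3\equiv4\,\nabla W'\cdot\nabla\psi,\\
  a_6&=2Da_5+La_4\equiv32\,\nabla W'\cdot\nabla D\psi+24\,\nabla W''\cdot\nabla\psi .
\end{align*}
On $Y$ we have $\nabla\psi=0$ and $\nabla D\psi=(Df)\nabla g$. Since $a_6=0$ on $Y$ and $\nabla_jf\ne0$, we conclude that
\begin{equation}\label{force}
  \nabla g\cdot\nabla(k\cdot\nabla_jW)=0\quad\text{on }Y\text{ near }z,\ \text{ for all }k .
\end{equation}

On $Y$, the vector $\nabla g$ has non-zero components only for indices in $J_g$, and $j\notin J_g$. So only the interaction contributes to \eqref{force}. With $z=(z_1,\dots,z_N)$, define
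\[
  p(x)=\sum_{i\in J_g}\nabla_ig(z)\cdot(\nabla w)(x-z_i).
\]
This is the potential of non-zero dipoles at distinct points. It is harmonic away from these points and unbounded near them.

Starting from $z$, move $x_j$ alone along the surface $f=0$. By \eqref{cyl} the configuration stays in $Y$, and the direction of $\nabla g$ does not change. As $\lambda\ne0$, \eqref{force} says that $\nabla p=0$ on a piece of this surface. By uniqueness in the analytic Cauchy problem, $p$ is constant. This contradiction proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
We first prove openness. Let $u_\nu\to u\in\mathcal B$, and let $\psi_\nu$ be normalized ground states for $u_\nu$ with more than two nodal domains. Since $E$ is isolated and of finite multiplicity, a subsequence converges in $L^2$ to a ground state $\psi$ for $u$. By elliptic estimates it converges locally uniformly off $\Sigma$. By Lemma~\ref{lem:stable}, $\psi$ has more than two nodal domains.

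For density we use a transversality argument of the kind introduced in \cite{Uhl}. Convolution with a Gaussian shows that the real analytic elements of $\mathcal B$ are dense; let $u_0$ be one of them. Let $\mathcal A$ be the separable Banach space of real functions
\[
  v=\sum_{k\in\Z^3}v_ke^{ik\cdot x},\qquad\|v\|=\sum_k|v_k|e^{|k|}<\infty .
\]
By Proposition~\ref{prop:tree}, it suffices to find arbitrarily small $v\in\mathcal A$ such that no ground state for $u_0+v$ has a crossing.

The multiplicity of $E$ is upper semicontinuous in $v$. So every small ball about $0$ contains an open ball $\mathcal O$ on which it has a constant value $r$. After shrinking $\mathcal O$, the Riesz projection provides a real basis of the eigenspace that depends analytically on $v\in\mathcal O$. Let $\psi_{v,c}$ be the ground state with coordinates $c\in\R^r\setminus\{0\}$ in this basis. By elliptic estimates it depends smoothly on $(v,c)$ in every local $C^s$ norm off $\Sigma$. Differentiating the eigenvalue equation in a direction $\dot v$ gives
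\begin{equation}\label{dot}
  \dot\psi+GU_{\dot v}\psi\in\ker L .
\end{equation}

Let $\mathcal T_m$ be the set of triples $(v,c,z)$ such that $z$ lies on a crossing of $\psi_{v,c}$ of order $m$. Fix $(v_0,c_0,z_0)\in\mathcal T_m$. By \eqref{lead}, two derivatives of $\psi_{v_0,c_0}$ of order $m-1$ have independent gradients at $z_0$. For $(v,c)$ near $(v_0,c_0)$, the common zeros of the same two derivatives of $\psi_{v,c}$, in a fixed neighbourhood of $z_0$, form a graph $\{X_{v,c}(y)\}$ over a ball in $\R^{n-2}$. Here $X_{v,c}(y)$ is analytic in $y$ and smooth in $(v,c)$.

If $(v,c,z)\in\mathcal T_m$ is close to $(v_0,c_0,z_0)$, then near $z$ its crossing is an open part of this graph. By analyticity,
\begin{equation}\label{cond}
  (\partial^\alpha\psi_{v,c})\big(X_{v,c}(y)\big)=0\quad\text{for all }y\text{ and all }|\alpha|\le m-2 .
\end{equation}
For $(v_0,c_0)$ the whole graph is a crossing $Y$ of order $m$, provided the neighbourhood is small. Since $\nabla\partial^\alpha\psi_{v_0,c_0}=0$ on $Y$, the $v$-derivative of the left side of \eqref{cond} at $(v_0,c_0)$ is $\partial^\alpha\dot\psi(X_{v_0,c_0}(y))$. By \eqref{dot} and Lemma~\ref{lem:key}, we can select $r+1$ of the equations \eqref{cond} whose $v$-derivatives are linearly independent.

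By the implicit function theorem there is a splitting $v=(v',v'')$, with $v''\in\R^{r+1}$, in which these equations locally read $v''=\Phi(v',c)$ for a smooth $\Phi$. Let $v'$ and $c$ run through small closed balls. The resulting set of $v$ is closed, since the ball in $\R^r$ is compact. It meets each slice $v'=\mathrm{const}$ in a null set, since $r<r+1$. So it is nowhere dense.

Thus every point of $\mathcal T_m$ has a neighbourhood in $\mathcal T_m$ whose projection to $\mathcal O$ is nowhere dense. By separability, countably many such neighbourhoods cover $\bigcup_m\mathcal T_m$. Baire's theorem now gives a $v\in\mathcal O$ for which no ground state has a crossing.
\end{proof}

\section{Discussion and proof of the weak coupling result}\label{sec:weak}

\subsection{Discussion and examples}
The following two familiar examples show why the variational principle alone cannot prove the conjecture.

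\begin{example}[Four nodal domains]\label{ex:four}
Take an atom with $\lambda=0$ and $N_1=N_2=5$. The ground state is a product of two Slater determinants. Each factor changes sign independently, so there are at least four nodal domains. This remains true for all small $u$.
\end{example}

\begin{example}[$N!$ nodal domains]
Put $N$ non-interacting electrons of equal spin in the potential $s^2+\omega^2|y|^2$, where $x=(s,y)\in\R\times\R^2$ and $\omega>N$. The ground state is a Gaussian times $\prod_{i<j}(s_i-s_j)$. It attains Ceperley's bound $N!$.
\end{example}

We shall see that the second phenomenon does not occur in the setting of Theorem~\ref{thm:weak}, and that the repulsion removes the first.

By scaling, case (a) of the theorem is equivalent to $V(x)=-1/|x|$ and $\lambda=1/Z$. In both cases, then,
\[
  H=H_0+\lambda I,\qquad H_0=\sum_j\big(-\Delta_j+V(x_j)\big),\qquad I=\sum_{i<j}w(x_i-x_j),
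\]
with $\lambda$ small. The lowest eigenvalue $E_0$ of $H_0$ is isolated. Its real eigenspace is the finite-dimensional space $\mathcal E_0=\mathcal F_{N_1}\otimes\mathcal F_{N_2}$, where $\mathcal F_M$ is the real ground state space of $M$ non-interacting electrons of equal spin. We write $\mathfrak A_M$ for the alternating group.

\subsection{Proof of Theorem~\ref{thm:weak}}
We need two lemmas. The first concerns $\lambda=0$; for closed shells it overlaps with \cite{Mit1,Mit2}.

\begin{lemma}\label{lem:free}
Let $M\in\{N_1,N_2\}$, $M\ge2$, and $0\ne F\in\mathcal F_M$.

Then $F$ has exactly two nodal domains, and $\nabla_1F$ does not vanish identically on $\{x_1=x_2\}$.
\end{lemma}

\begin{proof}
The second statement holds for any Slater determinant of our orbitals. Indeed, freezing all but two variables suitably gives a non-zero function $\varphi(x_1)\chi(x_2)-\chi(x_1)\varphi(x_2)$, and $\chi\nabla\varphi-\varphi\nabla\chi\not\equiv0$ by analyticity.

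On the torus, $F$ is a Slater determinant whose orbitals include $1$ and the sines of the three coordinates. Lemmas~\ref{lem:det} and \ref{lem:tiling} then give the first statement.

We turn to the atom. Its $s$-th shell is spanned by the functions $p_{s\ell}(r)e^{-r/(2s)}Y_{\ell m}$, $\ell<s$, where $r=|x|$, the $Y_{\ell m}$ are real spherical harmonics, and $p_{s\ell}$ is a polynomial of degree exactly $s-1$. For some $s\ge2$, the shells below $s$ (the core) are filled by $c$ electrons, and $q=M-c\ge1$ electrons lie in shell $s$. So $F$ is the antisymmetrized product of the core determinant and an element $\Theta\ne0$ of the $q$-th exterior power of shell $s$.

Consider first the orbitals of the second shell divided by the lowest orbital $e^{-r/2}$. They are the components of
\[
  \Phi(x)=(\Phi_0,\dots,\Phi_3)=e^{r/4}(4-r,\,x).
\]
As $x\to0$ we have $d\Phi_0=-\frac14x\cdot dx+O(r^2)$ and $d(\Phi_1,\Phi_2,\Phi_3)=dx+O(r)$. Looking at the terms of order $0$ and then of order $1$, we find that
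\begin{equation}\label{pull}
  \Phi^*\theta\not\equiv0\quad\text{for every constant two-form }\theta\ne0\text{ on }\R^4 .
\end{equation}
Hence Lemma~\ref{lem:det} applies to every determinant whose orbitals include the lowest one and two independent orbitals of the second shell.

Let $s=2$. The case $M=2$ follows from Lemma~\ref{lem:tiling}. For $M=4,5$ the element $\Theta$ is decomposable, so $F$ is a determinant of the kind just described. For $M=3$, $F$ is a positive function times
\[
  \Theta\big(\Phi(x_2)-\Phi(x_1),\,\Phi(x_3)-\Phi(x_1)\big).
\]
By \eqref{pull}, a suitable small equilateral triangle can be rotated through $2\pi/3$ in its plane without meeting a zero of $F$. So a nodal domain is $\mathfrak A_3$-invariant. This proves the first statement for $s=2$.

For general $s\ge2$, compactify $\R^3$ by a sphere at infinity and divide all orbitals by $(1+r)^{s-1}e^{-r/(2s)}$. They then extend continuously to the sphere. The core orbitals vanish on it, while those of shell $s$ remain independent. Choose $\omega_1,\dots,\omega_q$ on the sphere with $\Theta(\omega_1,\dots,\omega_q)\ne0$, and $x_1,\dots,x_c$ at which the core determinant is non-zero. Then $F\ne0$ at
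\[
  \bx^0=(x_1,\dots,x_c,\omega_1,\dots,\omega_q).
\]
If we freeze all the $\omega$'s except $\omega_i$, then $F$ becomes a non-zero determinant $F_i\in\mathcal F_{c+1}$, formed from the core and one orbital of shell $s$. Within a finite-dimensional space, $F_i$ is a limit of multiples of ordinary restrictions of $F$. So the second statement for $F_i$ implies the second statement for $F$.

Finally let $s\ge3$. Each $F_i$ has exactly two nodal domains, by Lemmas~\ref{lem:det} and \ref{lem:tiling}. Hence the component of $\{F\ne0\}$ containing $\bx^0$, in the compactified space, is invariant under the even permutations of $\{1,\dots,c,c+i\}$ for each $i$. These include all cycles $(1\,2\,j)$, which generate $\mathfrak A_M$. Removing the boundary from a connected open subset of a manifold with corners leaves it connected. So $F$ has an $\mathfrak A_M$-invariant nodal domain, and Lemma~\ref{lem:tiling} finishes the proof.
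\end{proof}

From now on we write a configuration as $(x,y)$, where $x=(x_1,\dots,x_{N_1})$ and $y=(y_1,\dots,y_{N_2})$ refer to the two spins. The next lemma uses a higher order form of Kato's cusp condition \cite{Kato}.

\begin{lemma}\label{lem:cusp}
Let $\varphi\in\mathcal E_0$, and let $z_0$ be a configuration in which $x_1=y_1$ is the only collision. Suppose that $\varphi=\beta(x,y)f(x)g(y)$ near $z_0$, with analytic factors. Suppose also that at $z_0$ we have $f=g=0$, while $\beta$, $\nabla_1f$, $\nabla_2f$, $\nabla_1g$, $\nabla_2g$ are all non-zero. Let $\xi\in W^{2,2}$ and $e\in\R$ satisfy
\begin{equation}\label{first}
  (H_0-E_0)\xi=(e-I)\varphi .
\end{equation}

Then $\xi$ is continuous near $z_0$, but its restriction to $Y=\{f=g=0\}$ is not $C^3$ in any neighbourhood of $z_0$.
\end{lemma}

\begin{proof}
Use orthonormal coordinates $(\rho,\eta)$ centred at $z_0$, with $\rho=(x_1-y_1)/\sqrt2$. Near $z_0$, equation \eqref{first} reads
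\[
  (\Delta-A)\xi=\frac{\varphi}{\sqrt2\,|\rho|}+\text{a smooth function},
\]
where $A$ is smooth. For smooth $B$ we have
\[
  (\Delta-A)(|\rho|B)=\frac{(T-|\rho|^2A)B}{|\rho|},\qquad T=2+2\rho\cdot\nabla_\rho+|\rho|^2\Delta .
\]
On homogeneous polynomials in $\rho$, the operator $|\rho|^2\Delta_\rho$ has non-negative eigenvalues, so $2+2\rho\cdot\nabla_\rho+|\rho|^2\Delta_\rho$ is invertible. The other terms of $T-|\rho|^2A$ raise the degree in $\rho$. Solving degree by degree, we find a smooth $B$ with
\[
  (T-|\rho|^2A)B=\varphi/\sqrt2+O(|\rho|^8).
\]
By elliptic regularity, $\xi-|\rho|B$ is $C^4$ near $z_0$.

The leading Taylor term of $\varphi/\sqrt2$ at $z_0$ is a harmonic polynomial
\[
  P=\big(a\cdot\rho+\ell_1(\eta)\big)\big(b\cdot\rho+\ell_2(\eta)\big).
\]
Here $a,b\ne0$ because $\nabla_1f,\nabla_1g\ne0$, and the linear forms $\ell_1,\ell_2$ are independent because $\nabla_2f,\nabla_2g\ne0$. The operator $T$ preserves total degree and is invertible on polynomials. So the Taylor series of $B$ begins with $Q=T^{-1}P$. If $P_i$ is the part of $P$ of degree $i$ in $\rho$, then $\Delta P_2=-\Delta P_0=2a\cdot b$, and one checks that
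\[
  Q=\tfrac12P_0+\tfrac14P_1+\tfrac16P_2+\tfrac1{18}(a\cdot b)|\rho|^2 .
\]
On the tangent space of $Y$ at $z_0$, the vector $\rho$ is arbitrary, $P_0=P_2$, and $P_1=-2P_2$. There,
\[
  Q=\tfrac16(a\cdot\rho)(b\cdot\rho)+\tfrac1{18}(a\cdot b)|\rho|^2 .
\]
This does not vanish identically, since the first form has rank one or two and the second has rank zero or three. Choose a smooth curve in $Y$ through $z_0$ whose tangent vector has $Q\ne0$. Along it, $\xi$ is a $C^4$ function of the parameter $t$ plus $c|t|^3+O(t^4)$, with $c\ne0$.
\end{proof}

We now prove the theorem. Suppose that it fails. Then there are $\lambda_\nu\downarrow0$ and normalized ground states $\psi_\nu$ with more than two nodal domains. Write
\[
  \psi_\nu=\varphi_\nu+\lambda_\nu\xi_\nu,\qquad\varphi_\nu\in\mathcal E_0,\quad\xi_\nu\perp\mathcal E_0 .
\]
If $E_0+\lambda_\nu e_\nu$ is the energy of $\psi_\nu$, then $(H_0-E_0)\xi_\nu=(e_\nu-I)\psi_\nu$. As $I$ is $H_0$-bounded, $e_\nu$ is bounded and $\xi_\nu$ is bounded in $W^{2,2}$. Along a subsequence, therefore, $e_\nu\to e$, $\psi_\nu\to\varphi\in\mathcal E_0\setminus\{0\}$ and $\xi_\nu\to\xi$ in $W^{2,2}$, and \eqref{first} holds. By elliptic estimates, the convergence also holds locally in $C^2$ off $\Sigma$.

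\smallskip
\emph{Step 1: The limit has four nodal domains.} The slices $\varphi(\cdot,y)$ and $\varphi(x,\cdot)$ lie in $\mathcal F_{N_1}$ and $\mathcal F_{N_2}$. By Lemma~\ref{lem:free}, each nodal domain of $\varphi$ is invariant under $\mathfrak A_{N_1}\times\mathfrak A_{N_2}$. By Lemma~\ref{lem:stable}, $\varphi$ has more than two nodal domains. So $N_1,N_2\ge2$, and by Lemma~\ref{lem:tiling} there are exactly four.

Label them $\Omega_{\pm\pm}$ in such a way that $\varphi>0$ on $\Omega_{++}$, odd permutations of $x$ change the first label, and odd permutations of $y$ change the second. The sign of $\varphi$ is then the product of the labels. For fixed $y$, the two nodal domains of a non-zero slice $\varphi(\cdot,y)$ are exchanged by an odd permutation of $x$. Hence the second label depends only on $y$. Likewise the first depends only on $x$.

Fix $(x^0,y^0)\in\Omega_{++}$ and put $f=\varphi(\cdot,y^0)$, $g=\varphi(x^0,\cdot)$. Wherever $\varphi fg\ne0$, the labels are the signs of $f$ and $g$. In particular,
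\begin{equation}\label{sign}
  \varphi(x,y)f(x)g(y)\ge0 .
\end{equation}

\smallskip
\emph{Step 2: A collision on the crossing.} By Lemma~\ref{lem:free} and analyticity, a generic configuration with $x_1=x_2=y_1=y_2$ satisfies $\nabla_1f=-\nabla_2f\ne0$ and $\nabla_1g=-\nabla_2g\ne0$. It also satisfies $f=g=0$. Move $x_2$ and $y_2$ slightly along the surfaces $f=0$ and $g=0$. This gives a point $z_0$ at which $f=g=0$, the four gradients are non-zero, and $x_1=y_1$ is the only collision.

By \eqref{sign}, $\varphi$ vanishes on both hypersurfaces near $z_0$, and $\varphi=\beta fg$ with $\beta\ge0$ analytic. Let $\beta_*$ and $P_*$ be the leading Taylor polynomials of $\beta$ and $fg$. The polynomial $P_*$ is harmonic, as $\nabla f\perp\nabla g$. So is $\beta_*P_*$, being the leading term of $\varphi$. Their product is non-negative, so they are not orthogonal on the unit sphere and must have the same degree. Thus $\beta(z_0)>0$, and Lemma~\ref{lem:cusp} applies at $z_0$.

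\smallskip
\emph{Step 3: Saddle values.} Near $z_0$ use analytic coordinates $(f,g,z)$ with $z\in Y$. For fixed $z$, the function $\varphi$ has a non-degenerate saddle at $f=g=0$. For $\theta$ close to $\varphi$ in $C^2$ near that point, let $\kappa(\theta,z)$ be the value of $\theta(\cdot,\cdot,z)$ at its nearby critical point. We claim that for each $z\in Y\setminus\Sigma$ near $z_0$,
\begin{equation}\label{saddle}
  \kappa(\psi_\nu,z)=0\quad\text{for large }\nu .
\end{equation}

Suppose that this value is positive for infinitely many $\nu$. Take a segment of small fixed length in the direction $(1,1)$, centred at the critical point. On it $\psi_\nu$ is convex, hence positive. Its endpoints converge to points of $\Omega_{++}$ and $\Omega_{--}$. Now $\Gamma^+$ preserves $\Omega_{++}\cup\Omega_{--}$. So, by Lemma~\ref{lem:stable}, the $\Gamma^+$-orbit of a point of $\Omega_{++}\setminus\Sigma$ lies in a single nodal domain of $\psi_\nu$. By Lemma~\ref{lem:tiling} this contradicts the choice of $\psi_\nu$. Negative values are excluded in the same way, using the direction $(1,-1)$ and the domains $\Omega_{+-},\Omega_{-+}$. This proves \eqref{saddle}.

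The $t$-derivative of $\kappa(\varphi_\nu+t\xi_\nu,z)$ is the value of $\xi_\nu$ at the critical point. Integrating over $0\le t\le\lambda_\nu$ and using \eqref{saddle}, we get
\begin{equation}\label{limit}
  \xi(z)=-\lim_{\nu\to\infty}\frac{\kappa(\varphi_\nu,z)}{\lambda_\nu}\qquad\text{for }z\in Y\setminus\Sigma\text{ near }z_0 .
\end{equation}

\smallskip
\emph{Step 4: The limit \eqref{limit} is analytic.} We use a device due to Bautin \cite{Bau}. The function $\kappa$ is analytic on $\mathcal E_0\times Y$ near $(\varphi,z_0)$. Its Taylor coefficients in $z$ at $z_0$ are analytic germs in $\theta\in\mathcal E_0$. The ring of such germs is Noetherian, so finitely many of the coefficients, say $\kappa_1,\dots,\kappa_p$, generate the same ideal as all of them. By Krull's intersection theorem,
\[
  \kappa(\theta,z)=\sum_{i=1}^p\kappa_i(\theta)h_i(\theta,z)
\]
near $(\varphi,z_0)$, with analytic $h_i$.

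Let $\mu_\nu=\max_i|\kappa_i(\varphi_\nu)|$. If $\mu_\nu=0$ infinitely often, the limit \eqref{limit} is zero. Otherwise a subsequence of $\kappa(\varphi_\nu,\cdot)/\mu_\nu$ converges, with all derivatives, to an analytic function $h$. One Taylor coefficient of $h$ has modulus one, so $h\not\equiv0$. Evaluating \eqref{limit} at a point where $h\ne0$ shows that $\mu_\nu/\lambda_\nu$ converges. Hence the limit \eqref{limit} is a constant multiple of $h$.

In either case, since $\xi$ is continuous and $Y\setminus\Sigma$ is dense in $Y$, the restriction $\xi|_Y$ is analytic near $z_0$. This contradicts Lemma~\ref{lem:cusp}, and Theorem~\ref{thm:weak} is proved. \qed

\appendix
\section{}

\begin{lemma}\label{lem:det}
Let $\mathcal L$ be an $M$-dimensional space of real analytic functions on a connected open subset of $\X$. Suppose that it contains $\varphi_0,\varphi_1,\varphi_2$ with $d(\varphi_1/\varphi_0)\wedge d(\varphi_2/\varphi_0)\not\equiv0$.

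Then the Slater determinant of a basis of $\mathcal L$ has a nodal domain that is invariant under $\mathfrak A_M$.
\end{lemma}

\begin{proof}
We may restrict to a small open set and divide by $\varphi_0$. So we work in a cube centred at the origin, with analytic coordinates $(s,t,t')$, and assume that $1,s,t\in\mathcal L$. For $\zeta\in\mathcal L$ close to $t$, the zero set $S_\zeta$ is a connected analytic graph over the $(s,t')$-square, and $\partial_t\zeta\ne0$. Let $\mathcal L_\zeta$ be the space of restrictions of $\mathcal L$ to $S_\zeta$. Pass to an open set of $\zeta$ on which $\dim\mathcal L_\zeta$ is constant. We claim that
\begin{equation}\label{dim}
  \dim\mathcal L_\zeta=M-1 .
\end{equation}
This is a local form of the classical fact that a general hyperplane section of a non-degenerate variety spans the hyperplane.

If \eqref{dim} fails, the kernels of the restriction maps form an analytic vector bundle of rank at least two. Choose a local analytic section $\chi_\zeta\notin\R\zeta$. On a smaller open set of $\zeta$, its order of vanishing $l\ge1$ along $S_\zeta$ is constant. Thus $\chi_\zeta=h_\zeta\zeta^l$, where $h_\zeta$ is jointly analytic and not identically zero on $S_\zeta$. Differentiating $l$ times with respect to $\zeta$ and restricting to $S_\zeta$ gives
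\begin{equation}\label{mult}
  h_\zeta\,\zeta_1\cdots\zeta_l\in\mathcal L_\zeta\quad\text{for all }\zeta_1,\dots,\zeta_l\in\mathcal L_\zeta .
\end{equation}
An analytic function that multiplies $\mathcal L_\zeta$ into itself satisfies a polynomial equation, and so is constant on $S_\zeta$. If $l=1$, this applies to $h_\zeta$. Subtracting that constant times $\zeta$ from $\chi_\zeta$, we may assume that $l\ge2$. Then, by \eqref{mult}, multiplication by $h_\zeta$ maps $\mathcal L_\zeta+s\mathcal L_\zeta$ injectively into $\mathcal L_\zeta$. So $s\mathcal L_\zeta\subset\mathcal L_\zeta$, and $s$ is constant on $S_\zeta$, which is false. This proves \eqref{dim}.

Fix such a $\zeta$ and complete it to a basis of $\mathcal L$ by $\chi_0,\dots,\chi_{M-2}$. By \eqref{dim}, the determinant of the $\chi_i$ is non-zero at some $M-1$ points of $S_\zeta$. They are therefore independent on an analytic curve $c(\sigma)$ in $S_\zeta$ passing close to these points. Their Wronskian along $c$ is then non-zero somewhere, say at $\sigma=0$. After a change of basis, $\chi_i(c(\sigma))=\sigma^i+O(\sigma^{M-1})$.

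Let $c(\sigma,\tau)$ be the point reached by moving from $c(\sigma)$ in the $t$-direction until $\zeta=\tau$. Place the electrons at $x_j=c(\varepsilon\sigma_j,\varepsilon^M\tau_j)$. As $\varepsilon\to0$, the Slater determinant divided by a power of $\varepsilon$ converges locally uniformly to
\[
  F_0(\sigma,\tau)=\det\big(1,\sigma_j,\dots,\sigma_j^{M-2},\tau_j\big)_{j=1}^M .
\]
For fixed $\sigma\in\R^M$ this is a linear form in $\tau$. It is non-zero exactly when $\sigma$ has at least $M-1$ distinct entries. The set of such $\sigma$ is connected, since its complement has codimension two. So $\{F_0>0\}$ is a bundle of open half-spaces over a connected base, and is connected.

A point of $\{F_0>0\}$ can therefore be joined within this set to each of its images under $\mathfrak A_M$. For small $\varepsilon$, the Slater determinant has no zero on the corresponding finitely many paths.
\end{proof}

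\end{document}
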